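\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,fullpage,bm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examplecore}[theorem]{Example}
\newenvironment{example}{\begin{examplecore}\rm}{\hfill$\Box$\end{examplecore}}

\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\eCSP}{\exists\mathrm{CSP}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Sg}{\mathrm{Sg}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\bw}{{\bm w}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbU}{\mathbb{U}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caI}{\mathcal{I}}
\newcommand{\caV}{\mathcal{V}}
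\newcommand{\SDJ}{\mathrm{SD}(\vee)}
\newcommand{\abs}{\trianglelefteq}

\begin{document}

\title{Sublinear-Query Testability of Assignments to\\ Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a finite relational structure $\bfA$. Given an $n$-variable instance of $\CSP(\bfA)$ and query access to an assignment, we wish to distinguish solutions from assignments that are $\epsilon$-far from every solution. Chen, Valeriote, and Yoshida determined when constantly many queries suffice, and asked when sublinearly many do. We answer their question, obtaining a trichotomy for all finite structures:
\begin{itemize}
\itemsep=0pt
\item With majority and Maltsev polymorphisms, constantly many queries suffice, as was known.
\item Otherwise, if the polymorphisms of $\bfA$ generate a congruence join semidistributive variety, then the query complexity is super-constant, but there is a one-sided error tester with $O(n^{1-\alpha}/\epsilon)$ queries, where $\alpha>0$ depends only on $\bfA$.
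\item In all remaining cases $\Omega(n)$ queries are necessary, even with two-sided error.
\end{itemize}
The middle class is strictly larger than the corresponding class of structures with a near-unanimity polymorphism, and no single $\alpha>0$ works for all of it.

We also answer their second question, on instances with existentially quantified variables: without a near-unanimity polymorphism, such instances require linearly many queries even with two-sided error. Thus quantifiers change the boundary of sublinear-query testability, already on a four-element domain.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Background}

A property tester reads a small part of an object and decides whether the object has a property or is far from having it. We study the property of being a solution to a known instance of a constraint satisfaction problem (CSP).

A \emph{template} is a finite relational structure $\bfA=(A;\Gamma)$ with finitely many relations. An instance $\caI$ of $\CSP(\bfA)$ has a set $V$ of $n$ variables, constraints with relations from $\Gamma$, and nonnegative weights $\bw(v)$ of sum $1$. An assignment $f:V\to A$ is \emph{$\epsilon$-far} if every solution differs from $f$ on a set of weight more than $\epsilon$. An \emph{$\epsilon$-tester} knows $\caI$ and may query values of $f$. It must accept solutions and reject $\epsilon$-far assignments, each with probability at least $2/3$. It has \emph{one-sided error} if it never rejects a solution. In the variant $\eCSP(\bfA)$, an instance may have additional, existentially quantified variables. These have no weight, cannot be queried, and do not count towards $n$.

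Chen, Valeriote, and Yoshida~\cite{CVY16,CVY19} proved that $\CSP(\bfA)$ is constant-query testable exactly when $\bfA$ has majority and Maltsev polymorphisms. In~\cite{CVY16} they also proved that $\eCSP(\bfA)$ is sublinear-query testable with one-sided error exactly when $\bfA$ has a near-unanimity polymorphism. They posed two problems: to characterize sublinear-query testability for $\CSP(\bfA)$, and to classify $\eCSP(\bfA)$ for two-sided error. This paper solves both.

\subsection{Contributions}

A \emph{polymorphism} of $\bfA$ is an operation on $A$ which, applied coordinatewise, preserves each relation in $\Gamma$. A \emph{near-unanimity} operation has arity at least three and returns $x$ whenever all but at most one of its arguments equal $x$. The ternary ones are the \emph{majority} operations. A \emph{Maltsev} operation satisfies $m(x,y,y)=m(y,y,x)=x$. The condition that governs sublinear-query testability is the following.

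\begin{definition}\label{def:sd}
A template (respectively, an algebra) is $\SDJ$ if it has ternary polymorphisms (respectively, term operations) $d_0,\dots,d_m$ with $d_0(x,y,z)=x$, $d_m(x,y,z)=z$, and, for $i<m$,
\begin{align*}
d_i(x,y,y)&=d_{i+1}(x,y,y)\quad\text{and}\quad d_i(x,y,x)=d_{i+1}(x,y,x)&&\text{if $i$ is even},\\
d_i(x,x,y)&=d_{i+1}(x,x,y)&&\text{if $i$ is odd}.
\end{align*}
\end{definition}

These identities characterize congruence join semidistributive varieties~\cite{HM,KK}. A template fails to be $\SDJ$ exactly when, with the help of constants, it can express Horn clauses or linear equations on a quotient of a definable subset (Theorem~\ref{the:divisor}).

\begin{theorem}\label{the:main}
Every template $\bfA$ falls under one of the following cases.
\begin{itemize}
\itemsep=0pt
\item[(1)] $\bfA$ has majority and Maltsev polymorphisms. Then $\CSP(\bfA)$ is constant-query testable with one-sided error.
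\item[(2)] Case (1) fails and $\bfA$ is $\SDJ$. Then $\CSP(\bfA)$ is not constant-query testable, but it has a non-adaptive one-sided error $\epsilon$-tester with $O(n^{1-\alpha}/\epsilon)$ queries, where $\alpha=\alpha(\bfA)>0$.
\item[(3)] $\bfA$ is not $\SDJ$. Then, for some $\epsilon>0$, every $\epsilon$-tester for $\CSP(\bfA)$ needs $\Omega(n)$ queries, even with two-sided error.
\end{itemize}
\end{theorem}

Case (1) and the lower bound in (2) are from~\cite{CVY16,CVY19}. The main new result is the tester in (2). Such a tester was previously known for templates with a near-unanimity polymorphism~\cite{BY,CVY16}. Case (3) builds on known lower bounds for linear equations and Horn clauses~\cite{BHR,BY,Y16}; we give a full proof. The theorem exhibits a gap: if $o(n)$ queries suffice for every fixed $\epsilon$, then so do $O(n^{1-\alpha})$ non-adaptive queries with one-sided error.

\begin{example}\label{ex:H}
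For $D\ge2$, let $\bfH_D$ have domain $\{0,1\}^D$, unary relations $\{(0,\dots,0)\}$ and $\{(1,\dots,1)\}$, and the ternary relations
\[
R_j=\{(x,y,z)\mid x_j\wedge y_{j+1}\le z_{j+1}\},\qquad 1\le j<D.
\]
Thus a bit at level $j$ can switch on an implication at level $j+1$. We check in Section~\ref{sec:exponent} that $\bfH_D$ is $\SDJ$ and has no near-unanimity polymorphism.
\end{example}

These templates show that the exponent in Theorem~\ref{the:main} has to depend on $\bfA$.

\begin{theorem}\label{the:exponent}
There are absolute constants $\epsilon,a>0$ such that, for every $D\ge3$, every $\epsilon$-tester for $\CSP(\bfH_D)$ needs $\Omega(n^{1-a/D})$ queries, even with two-sided error.
\end{theorem}

Finally, we remove the restriction to one-sided error from the trichotomy for $\eCSP$ in~\cite{CVY16}.

\begin{theorem}\label{the:ecsp}
If $\bfA$ has no near-unanimity polymorphism, then, for some $\epsilon>0$, every $\epsilon$-tester for $\eCSP(\bfA)$ needs $\Omega(n)$ queries, even with two-sided error.
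\end{theorem}

In particular, for the four-element template $\bfH_2$, the problem $\CSP(\bfH_2)$ is sublinear-query testable while $\eCSP(\bfH_2)$ is not.

\subsection{Proof outline}

\paragraph{$\bfA$ is $\SDJ$ $\Rightarrow$ $\CSP(\bfA)$ is sublinear-query testable.}
The tester queries the heavy variables and a random sample of the variables, and accepts if the answers extend to a solution. After a change of domain, $f$ becomes a constant assignment $0$. We must show that if some solution vanishes on the sample, then some solution has small support.

By fixing the values of a few variables, we can arrange that $0$ satisfies all remaining constraints. The task then is to \emph{truncate} a solution: to keep its values on a given small set and make it zero almost everywhere else. The constant $0$ now preserves the constraints. Using it and the $\SDJ$ condition, we construct a chain of retracts $A=U_0\supsetneq U_1\supsetneq\dots\supsetneq\{0\}$. For each $i$ there is an operation that is idempotent on $U_i$ and sends every tuple $(0,\dots,x,\dots,0)$ with $x\in U_i$ into $U_{i+1}$.

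We truncate by induction along this chain. The operation for $U_i$ and the induction hypothesis produce many truncatable solutions. Absorption arguments show that they realize all the local patterns of a suitable set $K$ of solutions having the prescribed values. A theorem of Barto then yields a member of $K$ and a truncatable solution that agree on an entire separating layer of variables, and we glue them along that layer.

\paragraph{Lower bounds.}
All three lower bounds use one family of sparse linear codes that are hard to test and correct erasures in logarithmically many rounds. For Theorem~\ref{the:main}, we encode the parity checks or the decoder by $O(n)$ constraints. For Theorem~\ref{the:exponent}, we spread the rounds of decoding over the $D$ levels. For Theorem~\ref{the:ecsp}, we use a cube term blocker to define the set of partial codewords directly.

\subsection{Related work}

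Fischer et al.~\cite{FLNRRS} gave an $O(\sqrt n)$-query tester for 2-CNF assignments. Ben-Sasson, Harsha, and Raskhodnikova~\cite{BHR} proved linear lower bounds for 3-CNFs and linear equations. Bhattacharyya and Yoshida~\cite{BY} proved a linear lower bound for Horn 3-SAT and classified Boolean templates, and Yoshida~\cite{Y16} classified list homomorphism problems for graphs. In both classifications the sublinear cases have near-unanimity polymorphisms. For general templates, a linear lower bound is given in~\cite{CVY16} when congruence meet semidistributivity fails.

Larose and Tesson~\cite{LT} conjectured that $\SDJ$ characterizes the core templates whose CSPs are solvable in linear Datalog. Our proof neither uses nor establishes that conjecture. Fei~\cite{Fei} and Yoshida~\cite{Y26} recently classified a different testing problem, in which one queries a bounded-degree \emph{instance} to test its satisfiability. There the boundary is bounded width, so Horn-SAT lies on the easy side.

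Our tools include the retracts and traces of tame congruence theory~\cite{HM} and the absorption theory of Barto and Kozik~\cite{BK12}. Lemma~\ref{lem:helly} is a standard absorption argument (compare~\cite{BKaz}), and Lemma~\ref{lem:center} is a version of Zhuk's result that centers absorb~\cite{Zhuk}. The disjoint-violations argument in Lemma~\ref{lem:sample} follows~\cite{FLNRRS,BY}. Lemma~\ref{lem:code} adapts the construction of~\cite{BHR}, and its use for decoding follows the idea of expander codes~\cite{SS}.

\subsection{Open problems}

We do not determine the exact query complexity within case (2) of Theorem~\ref{the:main}, and the exponent $\alpha$ given by our proof is very small. Even for $(\{0,1\};\le)$, the question is tied to the density of Ruzsa--Szemer\'edi graphs~\cite{FLNRRS}. It would be interesting to know whether every template without a near-unanimity polymorphism requires $n^{\Omega(1)}$ queries.

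\subsection{Organization}

Section~\ref{sec:pre} collects the algebraic tools. Section~\ref{sec:upper} constructs the tester. Section~\ref{sec:lower} proves the linear lower bounds, and Section~\ref{sec:exponent} treats the templates $\bfH_D$.

\section{Preliminaries}\label{sec:pre}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. A lower bound on query complexity is understood to hold for infinitely many $n$. For $R\subseteq A^V$ and $X\subseteq V$, let $\pr_XR=\{g|_X\mid g\in R\}$.

\subsection{Algebras and varieties}

An operation $\varphi$ is \emph{idempotent} if $\varphi(x,\dots,x)=x$, and an algebra is idempotent if all its operations are. We write $R\le\bbA$ if $R$ is a subuniverse of $\bbA$, $\Sg(G)$ for the subuniverse generated by $G$, and $\caV(\bbA)$ for the variety generated by $\bbA$. A \emph{polynomial} is a term operation with some arguments replaced by constants. A \emph{divisor} is a homomorphic image of a subalgebra. In an idempotent algebra, congruence classes are subuniverses, and fixing some coordinates of a subuniverse of a power gives a subuniverse.

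The identities of Definition~\ref{def:sd} force all $d_i$ to be idempotent. Hence a template is $\SDJ$ if and only if its algebra of idempotent polymorphisms is. We use the following published results.

\begin{theorem}[{Hobby and McKenzie~\cite[Theorem 9.11, Lemmas 2.10 and 4.17]{HM}}]\label{the:tct}
A finite algebra $\bbB$ is $\SDJ$ if and only if $\caV(\bbB)$ omits types $\mathbf1$, $\mathbf2$, and $\mathbf5$. In that case, let $\theta$ be a maximal proper congruence of $\bbB$. There is a family of two-element subsets of $B$, the \emph{traces}, which together with the $\theta$-classes connect $B$. On each trace, both lattice operations are restrictions of polynomials of $\bbB$.
\end{theorem}

In particular, the variety generated by a finite $\SDJ$ algebra omits types $\mathbf1$ and $\mathbf2$, that is, it is congruence meet semidistributive. So the next theorem applies to finite idempotent $\SDJ$ algebras.

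\begin{theorem}\label{the:bw}
Let $\bbU$ be a finite idempotent algebra with $\caV(\bbU)$ congruence meet semidistributive.
\begin{itemize}
\itemsep=0pt
\item[(a)] {\rm(Barto and Kozik~\cite{BK12})} $\bbU$ has a \emph{cyclic} term operation, that is, one of arity $m\ge2$ satisfying $w(x_1,\dots,x_m)=w(x_2,\dots,x_m,x_1)$.
\item[(b)] {\rm(Barto~\cite{Barto}, building on~\cite{BK14})} If $Z$ is finite and nonempty $R,R'\le\bbU^Z$ have the same projection onto every set of at most two coordinates, then $R\cap R'\ne\emptyset$.
\end{itemize}
\end{theorem}

Part (b) is the solvability of $(2,3)$-minimal instances, applied to the instance whose two constraints $R,R'$ have scope $Z$.

\begin{theorem}[Valeriote~\cite{Val}, Szendrei~\cite{Sze}; see also~\cite{LT}]\label{the:divisor}
A finite idempotent algebra fails to be $\SDJ$ if and only if it has a divisor $\bbQ$ such that $|Q|\ge2$, every proper subuniverse of $\bbQ$ has at most one element, and one of the following holds.
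\begin{itemize}
\itemsep=0pt
\item[(a)] $\bbQ$ is term equivalent to a two-element set or a two-element semilattice.
\item[(b)] $\bbQ$ is affine over an elementary abelian $p$-group, for some prime $p$.
\end{itemize}
\end{theorem}

In case (a), after naming the elements suitably, $\bbQ$ preserves the relation $x\wedge y\le z$ on $\{0,1\}$. In case (b) it preserves $x+y=z$.

\subsection{Absorption}

Fix a finite idempotent $\SDJ$ algebra $\bbU$, and consider subuniverses of its finite powers. A nonempty subuniverse $B\subseteq P$ \emph{absorbs} $P$, written $B\abs P$, if some term operation $\varphi$ satisfies $\varphi(B,\dots,B,P,B,\dots,B)\subseteq B$ for every position of $P$. We call $\varphi$ a \emph{witness}. For operations $\varphi$ and $\psi$, the \emph{star product} $\varphi*\psi$ substitutes into each argument of $\varphi$ a copy of $\psi$ on its own variables. Repeated star products of $\varphi$ with itself are its \emph{star powers}.

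We use the following elementary facts~\cite{BK12}. Absorption is transitive, and it is preserved by images and preimages under surjective homomorphisms. A star product of witnesses is a common witness, so a nonempty intersection of absorbing subuniverses is absorbing. For each $b$, there is therefore a single operation witnessing all absorptions between subuniverses of $\bbU,\dots,\bbU^b$. Let $\ell(b)$ be an upper bound on its arity. Finally, a minimal absorbing subuniverse has no proper absorbing subuniverse, and neither does any of its projections.

\begin{lemma}\label{lem:helly}
Let $K\le\bbU^V$. For each $X$ in a family $\mathcal X$ of subsets of $V$ of size at most $b$, let $Q_X\abs\pr_XK$. Put
\[
K^*=\{g\in K\mid g|_X\in Q_X\text{ for all }X\in\mathcal X\}.
\]
Let $X_0\subseteq V$ and $x\in U^{X_0}$. Suppose that for every choice of at most $\ell(b)$ sets $X\in\mathcal X$, some $g\in K$ extends $x$ and has $g|_X\in Q_X$ for the chosen sets. Then $K^*\abs K$ and $x\in\pr_{X_0}K^*$.
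\end{lemma}
\begin{proof}
Let $\varphi$ be the common witness, of arity $m\le\ell(b)$. We show by induction on $j$ that any $j$ of the conditions hold for some extension of $x$ in $K$. For $j>\ell(b)$, choose extensions $g_1,\dots,g_m$ of $x$ such that $g_i$ meets all $j$ conditions except possibly the $i$th. Then $\varphi(g_1,\dots,g_m)$ extends $x$ and meets all of them. So $K^*$ contains an extension of $x$, and $\varphi$ witnesses $K^*\abs K$.
\end{proof}

\begin{lemma}\label{lem:center}
Let $R\le P\times P'$ project onto both factors, and suppose that $P\times\{o\}\subseteq R$. Assume that no proper absorbing subuniverse of $P'$ contains $o$. If $B\abs P$ and $B$ has no proper absorbing subuniverse, then $B\times P'\subseteq R$.
\end{lemma}
\begin{proof}
For $x\in P'$, let $F(x)=\{z\in B\mid(z,x)\in R\}$, a subuniverse of $B$. The set $\{x\mid F(x)\ne\emptyset\}$ absorbs $P'$ and contains $o$, so it equals $P'$. The set $Z=\{x\mid F(x)=B\}$ is a subuniverse containing $o$. It remains to show that $Z\abs P'$.

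Let $w$ be a cyclic term operation. Let $x'$ be a value of $w$ with one argument $x$ and all others in $Z$. Then
\[
F(x')\supseteq w(B,\dots,F(x),\dots,B)\supseteq F(x).
\]
By cyclicity, the middle set does not depend on the position of $F(x)$. If $F(x)\ne B$, then $F(x)$ does not absorb $B$, so the second inclusion is strict. Consequently the $|B|$th star power of $w$ witnesses $Z\abs P'$.
\end{proof}

\section{Sublinear-Query Testability}\label{sec:upper}

In this section we prove the upper bound in Theorem~\ref{the:main}. Fix a finite idempotent $\SDJ$ algebra $\bbA$, an element $0\in A$, and an integer $r\ge1$. A \emph{system} on $V$ is a set of constraints $(X,R)$ with $X\subseteq V$, $1\le|X|\le r$, and $R\le\bbA^X$. Its set of solutions is denoted by $\Sol(\caI)$. The \emph{support} of $g\in A^V$ is $\supp(g)=\{v\mid g(v)\ne0\}$. We also write $0$ for an all-zero tuple. The tester will follow from the next statement.

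\begin{theorem}\label{the:repair}
There is a constant $C$, depending only on $\bbA$ and $r$, with the following property. Let $\caI_0$ be a system on $n\ge2$ variables, and let $T$ contain each variable independently with probability $p\in(0,1]$. With probability at least $9/10$, if $\caI_0$ has a solution vanishing on $T$, then it has a solution whose support has size at most $(2\log n/p)^C$.
\end{theorem}

Until Section~\ref{sec:together}, all constants, including exponents written as $O(1)$, depend only on $\bbA$ and $r$ unless stated otherwise.

\subsection{A chain of retracts}

Let $\caC$ be the clone generated by the operations of $\bbA$ and the constant $0$. Its members send $(0,\dots,0)$ to $0$, and they preserve every subuniverse of a power of $\bbA$ that contains $0$. A system is \emph{pointed} if $0$ is a solution. Thus $\caC$ preserves the constraints and the solution set of a pointed system.

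A \emph{retract} is a set $U=e(A)$, where $e\in\caC$ is unary and $e\circ e=e$. Let $\bbU$ be the algebra on $U$ whose operations are the restrictions of those $\sigma\in\caC$ that have range in $U$ and satisfy $\sigma(x,\dots,x)=x$ for $x\in U$. These operations form a clone on $U$, and we identify each with a representative in $\caC$. The algebra $\bbU$ is idempotent, and the operations $e\circ d_i$ show that it is $\SDJ$.

\begin{lemma}\label{lem:meet}
Let $\bbE$ be a finite idempotent $\SDJ$ algebra, $M\subseteq E$, $a_0\in M$, and $b_0\in E\setminus M$. There is a binary polynomial $\pi$ of $\bbE$ with
\[
\pi(a_0,a_0)=\pi(a_0,b_0)=\pi(b_0,a_0)\in M\qquad\text{and}\qquad\pi(b_0,b_0)\notin M.
\]
\end{lemma}
\begin{proof}
Call $(a,b)\in M\times(E\setminus M)$ \emph{accessible} if it is the image of $(a_0,b_0)$ under a unary polynomial. Choose an accessible pair for which $B=\Sg(\{a,b\})$ is as small as possible.

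We claim that every pair $(a',b')\in(B\cap M)\times(B\setminus M)$ is accessible and generates $B$. Write $b'=\varphi(a,b)$ for a term operation $\varphi$. The polynomial $\varphi(a,x)$ sends $(a,b)$ to $(a,b')$. So $(a,b')$ is accessible, and by minimality it generates $B$. Now write $a'=\psi(a,b')$. The polynomial $\psi(x,b')$ sends $(a,b')$ to $(a',b')$, and minimality applies again.

Let $\theta$ be a maximal proper congruence of $\bbB$. Its classes are proper subuniverses, so by the claim no class meets both $M$ and its complement. By Theorem~\ref{the:tct}, some trace $\{a',b'\}$ has $a'\in M$ and $b'\notin M$. Let $\wedge$ be a polynomial that acts on this trace as the minimum for the order $a'<b'$. Let $u$ be a polynomial sending $(a_0,b_0)$ to $(a',b')$. Take $\pi(x,y)=u(x)\wedge u(y)$.
\end{proof}

\begin{lemma}\label{lem:retract}
For every retract $U$ with $|U|\ge2$, there are a retract $U'\subsetneq U$ and an operation $\tau$ of $\bbU$ such that $\tau(0,\dots,x,\dots,0)\in U'$ for all $x\in U$ and all positions of $x$.
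\end{lemma}
\begin{proof}
Let $U=e(A)$. Call an operation $\sigma$ of $\bbU$ \emph{balanced} if the map $x\mapsto\sigma(0,\dots,x,\dots,0)$ on $U$ is independent of the position of $x$. Denote this map by $\sigma^\circ$. The $j$th star power of $\sigma$ is then balanced, with associated map $(\sigma^\circ)^j$. So some star power $\tau$ satisfies $\tau^\circ\circ\tau^\circ=\tau^\circ$. If $\sigma^\circ$ is not a permutation, then $\tau$ and $U'=\tau^\circ(e(A))$ are as required. We now find such a $\sigma$.

A cyclic operation of $\bbU$ is balanced. Either it is already suitable, or one of its star powers $w$, of arity $m\ge2$, satisfies
\[
w(0,\dots,x,\dots,0)=x\qquad\text{for all $x\in U$ and all positions.}
\]
Assume the latter. Let $\bbE\le\bbA^U$ be generated by the inclusion map $\iota:U\to A$ and the constant map $0$. Each element of $E$ is the restriction of a unary member of $\caC$. Let $M$ consist of those $a\in E$ for which $e\circ a$ is not a permutation of $U$. Then $0\in M$ and $\iota\notin M$. Lemma~\ref{lem:meet} gives a polynomial $\pi$ with
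\[
\pi(0,0)=\pi(0,\iota)=\pi(\iota,0)=a\in M,\qquad\pi(\iota,\iota)=b\notin M.
\]
As $\iota$ and $0$ generate $\bbE$, we can write $\pi(y_1,y_2)=\varphi(y_1,y_2,\iota,0)$ for a term $\varphi$. Define $\sigma_0\in\caC$ by
\[
\sigma_0(x_1,\dots,x_m)=e\bigl(\varphi(x_1,x_2,w(x_1,\dots,x_m),0)\bigr).
\]
For $x\in U$ we have $\sigma_0(x,\dots,x)=e(b(x))$, whereas $\sigma_0(0,\dots,x,\dots,0)=e(a(x))$ in every position. The inverse of the permutation $e\circ b$ is one of its powers, so it is the restriction of a member of $\caC$. Composing $\sigma_0$ with this inverse gives a balanced operation $\sigma$ of $\bbU$ for which $\sigma^\circ$ is not a permutation.
\end{proof}

Choose the bounds $\ell(\cdot)$ to be valid for the algebras $\bbU$ of all the finitely many retracts, and set
\[
b=\max\{r,\,2\ell(2)+2\},\qquad k=b(\ell(b)+1),\qquad\Delta=|A|^b.
\]

\subsection{Cutting and gluing}

A \emph{cut} $\kappa$ consists of sets $W_0\subseteq W_1\subseteq\dots\subseteq W_{r+1}\subseteq V$ and a map $\eta:W_{r+1}\to A$. Its \emph{size} is $|W_{r+1}|$, and its \emph{boundary} is $\partial=W_{r+1}\setminus W_0$. A set $X$ of size at most $r$ misses one of the $r+1$ layers $W_{j+1}\setminus W_j$. For the least such $j$, put
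\[
X^-=X\cap W_j,\qquad X^+=X\setminus W_j\subseteq V\setminus W_{j+1}.
\]
Given a system $\caI$, define the system $\caI^\kappa$ on $V$ by replacing each constraint $(X,R)$ with
\[
\bigl(X^+,\ \{x\mid(\eta|_{X^-},x)\in R\}\bigr),
\]
and dropping it if $X^+=\emptyset$. We say that $\kappa$ is \emph{along $h$} if $\eta=h|_{W_{r+1}}$.

\begin{lemma}\label{lem:glue}
Let $\kappa$ be a cut along $h\in\Sol(\caI)$. Then $h\in\Sol(\caI^\kappa)$, and no constraint of $\caI^\kappa$ involves $W_0$. If $g\in\Sol(\caI^\kappa)$ agrees with $h$ on $\partial$, then the assignment equal to $h$ on $W_0$ and to $g$ elsewhere is a solution of $\caI$.
\end{lemma}
\begin{proof}
The first two assertions are immediate. For every constraint $(X,R)$, the glued assignment equals $h$ on $X^-$ and $g$ on $X^+$, so it satisfies the constraint.
\end{proof}

Now fix the system $\caI_0$. A system is \emph{derived} if it is obtained from $\caI_0$ by a sequence of cuts. Its \emph{cost} is one plus the number of cuts plus the sum of their sizes, minimized over such sequences. A cut is specified by giving a layer and a value for each variable of $W_{r+1}$. Hence at most $n^{O(s)}$ derived systems have cost at most $s$.

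Let $\rho$ be a positive integer to be chosen at the end; our constants will not depend on it. Let $T_1,\dots,T_\rho$ be independent samples, each containing each variable independently with probability $q=p/\rho$. We may couple them with $T$ so that their union is contained in $T$. For $0\le t\le\rho$, put
\[
\Sol_t(\caI)=\{g\in\Sol(\caI)\mid g\text{ vanishes on }T_1\cup\dots\cup T_t\}.
\]

\begin{lemma}\label{lem:sample}
There is $L\ge2$ with $L=O(q^{-k}\log(\rho n))$ such that, with probability at least $9/10$, the following holds simultaneously for all integers $s\ge1$, all derived systems $\caI$ of cost at most $s$, all $\gamma:W\to A$ with $|W|\le s$, and all $0\le t<\rho$.

If $\gamma$ extends to a member of $\Sol_{t+1}(\caI)$, then there is a set $D$ with $|D|\le sL$ such that, for every $Y\subseteq V\setminus D$ with $|Y|\le k$, some extension of $\gamma$ in $\Sol_t(\caI)$ vanishes on $Y$.
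\end{lemma}
\begin{proof}
Fix $s,\caI,\gamma,t$ and condition on $T_1,\dots,T_t$. Call a set of size at most $k$ \emph{bad} if no extension of $\gamma$ in $\Sol_t(\caI)$ vanishes on it. If $T_{t+1}$ contains a bad set, the hypothesis on $\gamma$ is false. We may thus assume that $\emptyset$ is not bad.

Take a maximal family of pairwise disjoint bad sets. If it has at most $sL/k$ members, its union serves as $D$. Otherwise $T_{t+1}$ contains one of its members, except with probability at most $\exp(-q^ksL/k)$. For each $s$ there are at most $\rho n^{O(s)}$ triples $(\caI,\gamma,t)$. A union bound over these triples and over $s$ completes the proof.
\end{proof}

From now on we fix samples satisfying Lemma~\ref{lem:sample}. The rest of the argument is deterministic.

\begin{lemma}\label{lem:layers}
Let $\caI$ be derived, of cost at most $s$, and let $|W_0|\le s$. There are sets $W_0\subseteq\dots\subseteq W_{r+1}$ with $|W_{r+1}|\le(sL)^{O(1)}$ such that
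\[
(g|_{X^-},0)\in R\qquad\text{for every constraint $(X,R)$ of $\caI$ and every $g\in\Sol_1(\caI)$.}
\]
In particular, if $\kappa$ uses these sets and is along a member of $\Sol_1(\caI)$, then $\caI^\kappa$ is pointed.
\end{lemma}
\begin{proof}
Given $W_j$, consider all assignments $\gamma$ to at most $r$ of its variables that extend to a member of $\Sol_1(\caI)$. Apply Lemma~\ref{lem:sample} to each, with $t=0$ and $s+r$ in place of $s$. Let $W_{j+1}$ be the union of $W_j$ and the resulting sets $D$. Then
\[
|W_{j+1}|\le|W_j|+(|A||W_j|+1)^r(s+r)L,
\]
which gives the size bound. If $X^-\subseteq W_j$ and $X^+\cap W_{j+1}=\emptyset$, then $g|_{X^-}$ extends to a solution vanishing on $X^+$, because $|X^+|\le r\le k$.
\end{proof}

\subsection{Truncating solutions}

\begin{definition}
An assignment $g$ is \emph{$(t,C)$-truncatable} in a derived system $\caI$ if the following holds. For every $s$ at least the cost of $\caI$ and every $W$ with $|W|\le s$, there is $g'\in\Sol_t(\caI)$ with $g'|_W=g|_W$ and $|\supp(g')|\le(sL)^C$. We call $g'$ a \emph{truncation} of $g$ on $W$.

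A retract $U$ is \emph{repairable with loss $c$} if there is a constant $C$ such that, for every pointed derived system $\caI$ and every $t$ with $1\le t\le\rho-c$, each member of $\Sol_{t+c}(\caI)\cap U^V$ is $(t,C)$-truncatable in $\caI$.
\end{definition}

Here $c$ and $C$ must work for all $\caI_0,p,\rho$ and all samples satisfying Lemma~\ref{lem:sample}. Cutting lets us drop pointedness and allow a few values outside $U$.

\begin{lemma}\label{lem:tail}
Let $U$ be repairable with loss $c$, and let $1\le t\le\rho-c$. Let $\caI$ be any derived system of cost at most $s$, and let $|W|\le s$. If $h\in\Sol_{t+c}(\caI)$ takes values in $U$ outside $W$, then some member of $\Sol_t(\caI)$ agrees with $h$ on $W$ and has support of size at most $(sL)^{O(1)}$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:layers} with $W_0=W$, and take the cut $\kappa$ along $h$. The system $\caI^\kappa$ is pointed, has cost $(sL)^{O(1)}$, and has $h$ as a solution. If $U=e(A)$, then $e\circ h$ belongs to $\Sol_{t+c}(\caI^\kappa)\cap U^V$ and agrees with $h$ outside $W_0$. Truncate $e\circ h$ on $\partial$ in $\caI^\kappa$, and glue the result to $h$ by Lemma~\ref{lem:glue}. Both pieces vanish on $T_1\cup\dots\cup T_t$, and gluing adds at most $|W_0|$ variables to the support.
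\end{proof}

\begin{lemma}\label{lem:induction}
Every retract is repairable with some constant loss.
\end{lemma}
\begin{proof}
We use induction on $|U|$. The case $U=\{0\}$ is trivial. Otherwise take $U'$ and $\tau$ from Lemma~\ref{lem:retract}, and let $U'$ be repairable with loss $c$. We show that $U=e(A)$ is repairable with loss $\Delta c+1$. Throughout the proof, absorption and generation refer to $\bbU$.

Let $\caI$ be a pointed derived system of cost at most $s$, and let $|W|\le s$. Let $t\ge1$, put $t'=t+\Delta c$, and let $g\in\Sol_{t'+1}(\caI)\cap U^V$. We must truncate $g$ on $W$.

\medskip\noindent\emph{Step 1: a set of solutions with the prescribed values.}
Put
\[
K_0=\{y\in\Sol_{t'}(\caI)\cap U^V\mid y|_W=g|_W\}.
\]
This is a subuniverse of $\bbU^V$. Take the set $D$ that Lemma~\ref{lem:sample} provides for $g|_W$ and $t'$, and put $W_0=W\cup D$. For every $Y\subseteq V\setminus W_0$ of size at most $k$, some member of $K_0$ vanishes on $Y$: apply $e$ to the extension given by that lemma.

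Call $X$ \emph{outer} if $X\subseteq V\setminus W_0$ and $1\le|X|\le b$. For outer $X$, let $P_X$ be the smallest absorbing subuniverse of $\pr_XK_0$ that contains $0$. Define
\[
K=\{y\in K_0\mid y|_X\in P_X\text{ for all outer }X\}.
\]
Any $\ell(b)+1$ outer sets cover at most $k$ variables. Lemma~\ref{lem:helly} therefore shows that $K\abs K_0$ and that $0\in\pr_XK$ for all outer $X$. Since $\pr_XK\abs\pr_XK_0$, the choice of $P_X$ and transitivity give
\begin{equation}\label{eq:P}
\pr_XK=P_X,\quad\text{and no proper absorbing subuniverse of $P_X$ contains $0$.}
\end{equation}

\medskip\noindent\emph{Step 2: cuts that retain all of $K$.}
Extend $W_0$ to $W_0\subseteq\dots\subseteq W_{r+1}$ by Lemma~\ref{lem:layers}, and let $\partial$ be the boundary. For $h\in K$, let $\kappa(h)$ be the cut along $h$ with these sets. Fix a minimal absorbing subuniverse $K'$ of $K$. We claim that
\begin{equation}\label{eq:retain}
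K\subseteq\Sol_{t'}(\caI^{\kappa(h)})\qquad\text{for every }h\in K'.
\end{equation}
Consider a constraint $(X,R)$ of $\caI$. There is nothing to check if $X^-$ or $X^+$ is empty. Otherwise $X^+$ is outer. Since $R$ contains $0$, the relation
\[
R'=R\cap(\pr_{X^-}K\times P_{X^+})
\]
is a subuniverse of $\bbU^X$. It contains $\pr_XK$, so it projects onto both factors. By Lemma~\ref{lem:layers} it contains $\pr_{X^-}K\times\{0\}$. Apply Lemma~\ref{lem:center} with $B=\pr_{X^-}K'$, using~\eqref{eq:P}. We obtain $\pr_{X^-}K'\times P_{X^+}\subseteq R$, which proves~\eqref{eq:retain}.

\medskip\noindent\emph{Step 3: generating the local patterns from zero.}
Let $G_0=\{0\}\subseteq U^V$. Let $G_{j+1}$ consist of all assignments of the following two forms:
\begin{itemize}
\itemsep=0pt
\item[(i)] $\sigma(y_1,\dots,y_\Delta)$, where $\sigma$ is a $\Delta$-ary operation of $\bbU$ and all $y_i\in G_j$;
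\item[(ii)] $\tau(y_1,\dots,y_m)$, where one argument lies in $K$ and all the others lie in $G_j$.
\end{itemize}
Fix an outer set $X$. The sets $\pr_XG_j$ form an increasing chain inside $P_X$, and each is determined by its predecessor. As $|P_X|\le\Delta$, the chain is constant from $j=\Delta$ on. The final set is a subuniverse by (i), since identifying repeated arguments reduces any operation to arity at most $\Delta$. It absorbs $P_X$ by (ii), and it contains $0$. Thus~\eqref{eq:P} gives $\pr_XG_\Delta=P_X$.

We can therefore choose a nonempty $G\subseteq G_\Delta$ with $|G|\le\Delta(|\partial|+1)^b$ and $\pr_XG=P_X$ for every outer $X\subseteq\partial$. Let $N=\Sg(G)$. Then $\pr_XN=P_X$ for all these $X$.

\medskip\noindent\emph{Step 4: matching on the whole boundary.}
We claim that some $h\in K'$ and some $y\in N$ agree on $\partial$. Assume $\partial\ne\emptyset$, and let $\mathcal X$ be the family of subsets of $\partial$ of size one or two. For $X\in\mathcal X$ we have $\pr_XK'\abs P_X=\pr_XN$. Put
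\[
N^*=\{y\in N\mid y|_X\in\pr_XK'\text{ for all }X\in\mathcal X\}.
\]
Take $X_0\in\mathcal X$ and $z\in K'$. The union of $X_0$ with at most $\ell(2)$ further members of $\mathcal X$ is outer, so some member of $N$ agrees with $z$ on this union. Lemma~\ref{lem:helly} gives $z|_{X_0}\in\pr_{X_0}N^*$. Hence $\pr_\partial N^*$ and $\pr_\partial K'$ have the same projections onto all sets of at most two coordinates. They intersect by Theorem~\ref{the:bw}(b), proving the claim.

\medskip\noindent\emph{Step 5: truncating and gluing.}
Fix these $h$ and $y$, and put $\caI'=\caI^{\kappa(h)}$. This system is pointed and has cost $(sL)^{O(1)}$. We show by induction on $j\le\Delta$ that every member of $G_j$ is $(t'-jc,C_j)$-truncatable in $\caI'$, for a constant $C_j$. The case $j=0$ is clear.

For the induction step, let $s'$ be at least the cost of $\caI'$, let $|W'|\le s'$, and consider a member of $G_{j+1}$. In its defining expression, replace each argument from $G_j$ by a truncation on $W'$. In case (ii), keep the argument from $K$; it solves $\caI'$ by~\eqref{eq:retain}. The resulting assignment $z$ lies in $\Sol_{t'-jc}(\caI')$ and has the required values on $W'$. Let $S$ be the union of the supports of the truncations used, so that $|S|\le(s'L)^{O(1)}$.

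In case (i), $\supp(z)\subseteq S$, so $z$ is the desired truncation. In case (ii), every value of $z$ outside $S$ has the form $\tau(0,\dots,x,\dots,0)$ with $x\in U$, and so lies in $U'$. Apply Lemma~\ref{lem:tail} to $U'$, $\caI'$, $z$, and the set $W'\cup S$. This gives a truncation in $\Sol_{t'-(j+1)c}(\caI')$ and completes the induction.

Finally, $y$ is obtained by applying an operation of $\bbU$ to the members of $G$. Apply the same operation to their truncations on $\partial$. The result lies in $\Sol_t(\caI')$ and agrees with $h$ on $\partial$. Its support lies in the union of $|G|$ sets of size $(sL)^{O(1)}$, so it also has size $(sL)^{O(1)}$. Glue it to $h$ by Lemma~\ref{lem:glue}. We obtain a member of $\Sol_t(\caI)$ with support of size $(sL)^{O(1)}$. On $W\subseteq W_0$ it agrees with $h$, and hence with $g$.
\end{proof}

\subsection{Putting things together}\label{sec:together}

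\begin{proof}[Proof of Theorem~\ref{the:repair}]
By Lemma~\ref{lem:induction}, the retract $A$ is repairable with some loss $c$. Choose $\rho=c+1$, and suppose that the samples satisfy Lemma~\ref{lem:sample}. A solution vanishing on $T$ belongs to $\Sol_\rho(\caI_0)$. Lemma~\ref{lem:tail}, with $U=A$, $W=\emptyset$, and $s=t=1$, gives a solution with support of size $L^{O(1)}$. Since $L=O(p^{-k}\log n)$, the theorem follows.
\end{proof}

\begin{theorem}\label{the:tester}
If $\bfA$ is $\SDJ$, then $\CSP(\bfA)$ has a non-adaptive one-sided error $\epsilon$-tester with $O(n^{1-\alpha}/\epsilon)$ queries, for some $\alpha=\alpha(\bfA)>0$.
\end{theorem}
\begin{proof}
Let $\bbA$ be the algebra of idempotent polymorphisms of $\bfA$, and let $r\ge1$ bound the arities in $\Gamma$. We apply Theorem~\ref{the:repair} to the power $\bbA^A$, with the tuple $(a)_{a\in A}$ as its element $0$. Let $C$ be the resulting constant, and put
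\[
\alpha=\frac1{C+2},\qquad p=n^{-\alpha},\qquad M=(2\log n/p)^C=O(n^{1-\alpha}).
\]
Call a variable \emph{heavy} if its weight exceeds $\epsilon/M$. The tester draws $T$ at rate $p$, and accepts without queries if $|T|>10pn$. Otherwise it queries $T$ and all heavy variables, and accepts if and only if the answers extend to a solution. It never rejects a solution, and it makes at most $10pn+M/\epsilon$ queries.

Suppose that $f$ is $\epsilon$-far. For $F:V\to A^A$, define $\bar F(v)=F(v)_{f(v)}$. Let $\caI_0$ be the system over $\bbA^A$ which says that $\bar F$ satisfies the given constraints and agrees with $f$ on the heavy variables. Whenever $F(v)=0$ we have $\bar F(v)=f(v)$. A solution of $\caI_0$ with support of size at most $M$ would thus give a solution within distance $\epsilon$ of $f$, so there is none. By Theorem~\ref{the:repair}, with probability at least $9/10$ no solution of $\caI_0$ vanishes on $T$.

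On the other hand, any solution $g$ agreeing with $f$ on $T$ and on the heavy variables would give such a solution. Indeed, take $F(v)=0$ where $g(v)=f(v)$, and let $F(v)$ be the constant tuple with entry $g(v)$ elsewhere. Since $\Pr[|T|>10pn]\le1/10$, the tester rejects with probability at least $4/5$.
\end{proof}

\section{Non Sublinear-Query Testability}\label{sec:lower}

We now prove Theorem~\ref{the:main}(3) and Theorem~\ref{the:ecsp}.

\subsection{Codes that are hard to test}

For a matrix $H$, a \emph{codeword} is a vector in $\ker H$. An element $v$ of a set $S$ of columns is \emph{exposed} if the support of some row meets $S$ exactly in $\{v\}$.

\begin{lemma}\label{lem:code}
For each prime $p$, there are integers $c,d$ and $\delta\in(0,1/2]$ such that, for infinitely many $n$, some matrix $H$ over $\bbF_p$ has the following properties.
\begin{itemize}
\itemsep=0pt
\item[(a)] $H$ has $n$ columns and at most $n$ rows, with at most $c$ nonzero entries per column and at most $d$ per row.
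\item[(b)] In every set of at most $\delta n$ columns, at least half the elements are exposed.
\item[(c)] At least $\delta n$ queries are needed to distinguish, with error at most $1/3$, codewords from words differing from every codeword in more than $\delta n$ positions.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $c\in\{8,9\}$ not divisible by $p$. Let $d\ge c$ be a large constant, let $d$ divide $n$, and put $m=cn/d$. Each column throws $c$ balls independently and uniformly into $m$ rows. Let $H_{iv}$ be the number of balls of column $v$ in row $i$, modulo $p$. We condition on each row receiving exactly $d$ balls, which gives (a). This is the most likely of at most $\binom{cn+m}{m}$ occupancy vectors, so it has probability at least $(e(d+1))^{-m}$.

Suppose that $y\in\bbF_p^m$ has at least $m/20$ nonzero entries. Some nonzero value occurs at least $m/(20p)$ times in $y$. Before conditioning, the entries of $yH$ are independent. Each is nonzero with probability at least $\beta=(20p)^{-c}$, because all $c$ balls may hit that value. By a Chernoff bound, $|\supp(yH)|<\beta n/2$ with probability at most $e^{-\beta n/8}$. For large $d$ we have $p^m(e(d+1))^me^{-\beta n/8}=o(1)$. So, even after conditioning, with probability $1-o(1)$,
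\begin{equation}\label{eq:dual}
|\supp(yH)|<\beta n/2\quad\Longrightarrow\quad|\supp(y)|<m/20\qquad\text{for all }y.
\end{equation}

Choose $\delta\le\beta/2$ with $e\,2^{c+2}d^2\delta\le1/2$. Under the conditioning, the balls are matched uniformly to $cn$ slots, $d$ in each row. Reveal one by one the balls of a set $S$ of $s\le\delta n$ columns. Each lands in a previously hit row with probability at most $csd/(cn-cs)\le2ds/n$. So at least $cs/4$ such repetitions occur with probability at most $2^{cs}(2ds/n)^{2s}$. The sum of these bounds over all nonempty $S$ is at most
\[
\sum_{1\le s\le\delta n}(e\,2^{c+2}d^2s/n)^s=o(1).
\]
Fix $H$ satisfying~\eqref{eq:dual} for which none of these events occurs. For every nonempty $S$ of size at most $\delta n$, more than $c|S|/2$ rows receive exactly one ball from $S$. This gives (b). It also shows that $Hx$ has at least two nonzero entries whenever $0<|\supp(x)|\le\delta n$. Hence, if $Hf$ is a unit vector $\mathbf e_i$, then $f$ differs from every codeword in more than $\delta n$ positions.

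For a set $Q$ of fewer than $\delta n$ columns, let $J_Q$ be the union of the supports of the vectors $y$ with $\supp(yH)\subseteq Q$. These vectors form a subspace, and a random member has expected support size at least $|J_Q|/2$. So $|J_Q|<m/10$ by~\eqref{eq:dual}. By linear duality, for $i\notin J_Q$ there is $x$ with $Hx=\mathbf e_i$ and $x|_Q=0$. For such $i$, a uniform solution of $Hf=\mathbf e_i$ and a uniform codeword have the same distribution on $Q$.

Let the positive input be a uniform codeword. For the negative input, choose $i\notin J_\emptyset$ uniformly and then a uniform solution of $Hf=\mathbf e_i$. In a decision tree of depth less than $\delta n$, consider a leaf with query set $Q$. We have $i\notin J_Q$ with probability at least $8/9$. So the negative input reaches this leaf with at least $8/9$ times the probability that the positive input does. An algorithm accepting codewords with probability at least $2/3$ therefore accepts the negative input with probability at least $16/27>1/3$. This proves (c).
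\end{proof}

We call a word \emph{close} if it differs from some codeword in at most $\delta n$ positions.

For $p=2$ we also need a monotone description of decoding. A \emph{literal} is a pair $(v,a)\in[n]\times\bbF_2$, and a word $f$ has the literal set $\langle f\rangle=\{(v,f(v))\mid v\in[n]\}$. For a set $\Lambda$ of literals, define $\Phi(\Lambda)$ by adding to $\Lambda$ all literals obtained as follows. If a row has support $Z\ni v$, and $(u,a_u)\in\Lambda$ for all $u\in Z\setminus\{v\}$, then add $(v,\sum_{u\in Z\setminus\{v\}}a_u)$. Call $\Lambda$ \emph{violating} if, for some row with support $Z$, it contains literals $(u,a_u)$, $u\in Z$, with $\sum_{u\in Z}a_u=1$. For a codeword $f$, the set $\langle f\rangle$ is fixed by $\Phi$ and is not violating.

\begin{lemma}\label{lem:decode}
If $|\langle f\rangle\setminus\Lambda|\le\delta n$ and $\Phi^j(\Lambda)$ is not violating for some $j\ge\log n+1$, then $f$ is close.
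\end{lemma}
\begin{proof}
Begin with the partial word $\langle f\rangle\cap\Lambda$. By Lemma~\ref{lem:code}(b), each application of $\Phi$ supplies a literal for at least half of the positions still missing. Thus $\Phi^j(\Lambda)\supseteq\langle f'\rangle$ for a word $f'$ that differs from $f$ in at most $\delta n$ positions. As $\langle f'\rangle$ is not violating, $f'$ is a codeword.
\end{proof}

\subsection{Templates that are not $\SDJ$}

Let $\bbA$ be the algebra of idempotent polymorphisms of $\bfA$. We recall the standard construction for defining its invariant relations.

\begin{lemma}\label{lem:gadget}
Let $R\le\bbA^j$ be nonempty, with no constant coordinate and no two identical coordinates. There is a set of constraints over $\bfA$ on distinct variables $x_1,\dots,x_j$, $(z_a)_{a\in A}$, and some auxiliary variables, with the following property. The solutions having $z_a=a$ for all $a$ project onto exactly $R$ on $(x_1,\dots,x_j)$.
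\end{lemma}
\begin{proof}
Use $A^{|R|}$ as the set of variables, with constraints saying that the assignment is a polymorphism. Let $z_a$ be the constant tuple $a$. Let $x_1,\dots,x_j$ be the rows of a matrix whose columns list $R$; these are distinct and nonconstant. The solutions in question are the idempotent polymorphisms of arity $|R|$. They preserve $R$ and include all projections.
\end{proof}

We call the $z_a$ \emph{anchors}. In both proofs below, $z_a$ has weight $1/(2|A|)$ and receives the value $a$. The remaining weight $1/2$ is spread evenly over $n$ or $2n$ \emph{main} variables, and all other variables have weight zero. We take
\[
\epsilon=\min\{\delta/4,\,1/(3|A|)\}.
\]
A solution within distance $\epsilon$ of the constructed assignment then preserves all anchors and changes at most $\delta n$ main variables.

\begin{proof}[Proof of Theorem~\ref{the:main}]
Given~\cite{CVY16,CVY19} and Theorem~\ref{the:tester}, only (3) remains. Take a divisor $\bbQ$ as in Theorem~\ref{the:divisor}, and let $R$ be the corresponding relation $x\wedge y\le z$ or $x+y=z$. We first encode the code by $O(n)$ constraints $R$ on $O(n)$ variables, allowing constants of $Q$ as arguments.

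In the affine case, take $H$ over $\bbF_p$ and regard $\bbF_p$ as a direct summand of the group $Q$. There is one main variable per position. Express each row equation by a chain of at most $pd$ additions, with auxiliary variables for partial sums. Encode a word by its entries and their partial sums. Projecting the main variables of any solution to $\bbF_p$ gives a codeword.

In the other case, take $p=2$ and one Boolean main variable per literal. The statement that the set $\Lambda$ of true literals satisfies $\Phi(\Lambda)=\Lambda$ and is not violating is a conjunction of $O(n)$ Horn clauses, each with at most $d$ premises. Express each clause by a chain of constraints $R$, with auxiliary variables for partial conjunctions. Encode $f$ by $\langle f\rangle$ and these partial conjunctions.

In both cases codewords are encoded by solutions, and each value of the encoding depends on at most $d$ positions. Moreover, if some solution differs from the encoding of $f$ in at most $\delta n$ main variables, then $f$ is close. In the Horn case this is Lemma~\ref{lem:decode}.

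Now let $\varphi:\bbB\to\bbQ$ be a surjective homomorphism with $\bbB\le\bbA$, and fix a representative in $B$ for each element of $Q$. Lemma~\ref{lem:gadget} applies to $\varphi^{-1}(R)$. Replace each constraint by a copy of the resulting gadget, with shared anchors and fresh auxiliary variables. Replace constants by the anchors of their representatives. This gives an instance of $\CSP(\bfA)$ with $\Theta(n)$ variables.

Lift the encoding of $f$ using the representatives. Inside each gadget, use a fixed satisfying extension of its three arguments if there is one, and fixed default values otherwise. A query now costs at most $3d$ queries to $f$, and codewords still give solutions. Conversely, a solution within distance $\epsilon$ preserves the anchors, so all arguments of gadgets have values in $B$. Apply $\varphi$ to these, and give variables occurring in no constraint their encoded values. This yields a solution over $Q$ that changes at most $\delta n$ main variables, so $f$ is close. By Lemma~\ref{lem:code}(c), an $\epsilon$-tester needs at least $\delta n/(3d)$ queries.
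\end{proof}

\subsection{Existentially quantified variables}

We need two facts about cube terms. First, a variety with a cube term is congruence modular, and a congruence distributive variety with a cube term has a near-unanimity term~\cite{BIMMVW}. Second, a finite idempotent algebra $\bbA$ without a cube term has a \emph{cube term blocker}~\cite{MMM}. This is a pair of subuniverses $\emptyset\ne B_0\subsetneq B$ such that $B^j\setminus(B\setminus B_0)^j\le\bbA^j$ for every $j\ge1$.

\begin{proof}[Proof of Theorem~\ref{the:ecsp}]
By Theorem~\ref{the:main}(3), we may assume that $\bbA$ is $\SDJ$. Then $\caV(\bbA)$ is congruence meet semidistributive. A cube term would make it congruence modular as well, hence congruence distributive, and would give a near-unanimity term. So $\bbA$ has a cube term blocker $(B_0,B)$.

Take $H$ over $\bbF_2$. Call a set of literals \emph{allowed} if it has size at most one or is contained in $\langle f\rangle$ for a codeword $f$. For $x\in B^{[n]\times\bbF_2}$, put $\Lambda(x)=\{\lambda\mid x_\lambda\notin B_0\}$, and let
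\[
R=\{x\mid\Lambda(x)\text{ is allowed}\}.
\]
Subsets of allowed sets are allowed. Hence $R$ is the intersection, over all sets $\Lambda$ that are not allowed, of the conditions ``$x_\lambda\in B_0$ for some $\lambda\in\Lambda$''. It is therefore a subuniverse. Since the empty set and all singletons are allowed, $R$ satisfies the hypotheses of Lemma~\ref{lem:gadget}. Quantify the auxiliary variables of its gadget. We get an instance of $\eCSP(\bfA)$ whose free variables are $2n$ main variables and the anchors.

Encode $f$ by giving a fixed value from $B\setminus B_0$ to the literals in $\langle f\rangle$, and a fixed value from $B_0$ to the others. Each query costs at most one query to $f$, and codewords give solutions. A solution within distance $\epsilon$ gives an allowed set containing at least $n-\delta n\ge2$ literals of $\langle f\rangle$, so $f$ is close. Lemma~\ref{lem:code}(c) completes the proof.
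\end{proof}

\section{Dependence of the Exponent on the Template}\label{sec:exponent}

We return to Example~\ref{ex:H}. Write $\mathbf0$ and $\mathbf1$ for the two constant vectors in $\{0,1\}^D$.

\begin{lemma}\label{lem:H}
For every $D\ge2$, the template $\bfH_D$ is $\SDJ$ and has no near-unanimity polymorphism.
\end{lemma}
\begin{proof}
For $j\in[D]$, define a ternary operation $\varphi_j$ coordinatewise. It acts as $x\wedge y\wedge z$ in coordinates $i<j$, as $x\wedge(y\vee z)$ in coordinate $j$, and as $x$ in coordinates $i>j$. These Boolean operations are monotone and idempotent. Whenever the one in coordinate $i$ returns $1$, it has value $1$ at every argument position on which the one in coordinate $i+1$ depends. It follows that $\varphi_j$ preserves each $R_i$.

The algebra with operations $\varphi_1,\dots,\varphi_D$ is a product of two-element algebras, each having the operation $x\wedge(y\vee z)$. None of these factors is of a kind listed in Theorem~\ref{the:divisor}. But any listed divisor $\bbQ$ of a product $\bbB_1\times\bbB_2$ of idempotent algebras is a divisor of a factor. Indeed, either the map onto $\bbQ$ factors through the first projection, or some fiber of that projection has an image with at least two elements. In the latter case the fiber is isomorphic to a subalgebra of $\bbB_2$, and its image is all of $Q$. Thus the product is $\SDJ$, and so is $\bfH_D$.

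For any $m\ge3$, impose $y^0=\mathbf1$, $y^m=\mathbf0$, and $R_1(x^i,y^{i-1},y^i)$ for $i\in[m]$. Projecting out the $y^i$ gives the relation ``some $x^i$ has first coordinate $0$''. An $m$-ary near-unanimity operation sends its $m$ tuples with one entry $\mathbf0$ and all other entries $\mathbf1$ to $(\mathbf1,\dots,\mathbf1)$, and so does not preserve it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:exponent}]
Take $H$ over $\bbF_2$, and put $h=\lceil(\log n+1)/(D-2)\rceil$. Membership of a given literal in $\Phi(\Lambda)$ is expressed by a monotone formula with at most $K=1+cd2^d$ leaves. Each leaf tests membership of a literal in $\Lambda$ or is the constant true. So membership in $\Phi^h(\Lambda)$ has such a formula with at most $K^h$ leaves. Convert it into a directed series-parallel network with one labelled edge per leaf. The formula is true exactly when edges with true labels contain a path from the source to the sink.

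Our instance has two variables constrained to equal $\mathbf0$ and $\mathbf1$, and a variable $x^j_\lambda$ for each literal $\lambda$ and each $j\in[D-1]$. For $j\le D-2$ and each $\lambda$, add a copy of the network for ``$\lambda\in\Phi^h(\Lambda)$''. Its source is $\mathbf1$, its sink is $x^{j+1}_\lambda$, and its other nodes are new variables. An edge from $y$ to $y'$ with label $\lambda'$ gives the constraint $R_j(x^j_{\lambda'},y,y')$. For a constant label, use $\mathbf1$ as the first argument. In addition, for each row and each choice of literals violating that row, add a path from $\mathbf1$ to $\mathbf0$ labelled by those literals. Here use $R_{D-1}$ and the variables $x^{D-1}_{\lambda'}$. Give each $x^1_\lambda$ weight $1/(2n)$ and all other variables weight zero. The number $N$ of variables satisfies $n\le N=O(nK^h)$.

Encode a word $f$ by setting $x^j_\lambda=\mathbf1$ if $\lambda\in\langle f\rangle$, and $x^j_\lambda=\mathbf0$ otherwise. An inner node receives $\mathbf1$ if it is reachable from the source of its network or path along edges whose labels are true for $\langle f\rangle$, and $\mathbf0$ otherwise. Each value depends on at most $K^h$ positions of $f$. If $f$ is a codeword, this assignment is a solution, because $\langle f\rangle$ is fixed by $\Phi$ and is not violating.

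Conversely, consider a solution within distance $\delta/2$ of the encoding. Let $\Lambda_j$ be the set of literals $\lambda$ for which the $j$th coordinate of $x^j_\lambda$ is $1$. Then $|\langle f\rangle\setminus\Lambda_1|\le\delta n$. The constraints force $\Lambda_{j+1}\supseteq\Phi^h(\Lambda_j)$ for $j\le D-2$, and they force $\Lambda_{D-1}$ to be non-violating. By Lemma~\ref{lem:decode}, $f$ is close.

By Lemma~\ref{lem:code}(c), a $(\delta/2)$-tester needs at least
\[
\frac{\delta n}{K^h}=\Omega\!\left(\frac N{K^{2h}}\right)=\Omega\!\left(N^{1-2\log K/(D-2)}\right)
\]
queries. Both $\delta$ and $K$ are absolute constants, so we may take $\epsilon=\delta/2$ and $a=6\log K$.
\end{proof}

\begin{thebibliography}{99}
\small
\itemsep=0pt
\bibitem{Barto} L.~Barto. The collapse of the bounded width hierarchy. \emph{J. Logic Comput.}, 26(3), 2016.
\bibitem{BKaz} L.~Barto and A.~Kazda. Deciding absorption. \emph{Internat. J. Algebra Comput.}, 26(5), 2016.
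\bibitem{BK12} L.~Barto and M.~Kozik. Absorbing subalgebras, cyclic terms, and the constraint satisfaction problem. \emph{Log. Methods Comput. Sci.}, 8(1), 2012.
\bibitem{BK14} L.~Barto and M.~Kozik. Constraint satisfaction problems solvable by local consistency methods. \emph{J. ACM}, 61(1), 2014.
\bibitem{BHR} E.~Ben-Sasson, P.~Harsha, and S.~Raskhodnikova. Some 3CNF properties are hard to test. \emph{SIAM J. Comput.}, 35(1), 2005.
\bibitem{BIMMVW} J.~Berman, P.~Idziak, P.~Markovi\'c, R.~McKenzie, M.~Valeriote, and R.~Willard. Varieties with few subalgebras of powers. \emph{Trans. Amer. Math. Soc.}, 362(3), 2010.
\bibitem{BY} A.~Bhattacharyya and Y.~Yoshida. An algebraic characterization of testable Boolean CSPs. In \emph{ICALP}, 2013.
\bibitem{CVY16} H.~Chen, M.~Valeriote, and Y.~Yoshida. Testing assignments to constraint satisfaction problems. In \emph{FOCS}, 2016. arXiv:1608.03017.
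\bibitem{CVY19} H.~Chen, M.~Valeriote, and Y.~Yoshida. Constant-query testability of assignments to constraint satisfaction problems. \emph{SIAM J. Comput.}, 48(3):1022--1045, 2019.
\bibitem{Fei} Y.~Fei. Unbounded-width CSPs are untestable in a sublinear number of queries. arXiv:2510.27012, 2025.
\bibitem{FLNRRS} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky. Monotonicity testing over general poset domains. In \emph{STOC}, 2002.
\bibitem{HM} D.~Hobby and R.~McKenzie. \emph{The Structure of Finite Algebras}. Contemp. Math. 76, AMS, 1988.
\bibitem{KK} K.~Kearnes and E.~Kiss. \emph{The Shape of Congruence Lattices}. Mem. Amer. Math. Soc. 222, 2013.
\bibitem{LT} B.~Larose and P.~Tesson. Universal algebra and hardness results for constraint satisfaction problems. \emph{Theoret. Comput. Sci.}, 410(18), 2009.
\bibitem{MMM} P.~Markovi\'c, M.~Mar\'oti, and R.~McKenzie. Finitely related clones and algebras with cube terms. \emph{Order}, 29(2), 2012.
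\bibitem{SS} M.~Sipser and D.~Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory}, 42(6), 1996.
\bibitem{Sze} \'A.~Szendrei. A survey on strictly simple algebras and minimal varieties. In \emph{Universal Algebra and Quasigroup Theory}, Heldermann, 1992.
\bibitem{Val} M.~Valeriote. A subalgebra intersection property for congruence distributive varieties. \emph{Canad. J. Math.}, 61(2), 2009.
\bibitem{Y16} Y.~Yoshida. Testing list $H$-homomorphisms. \emph{Comput. Complexity}, 25, 2016.
\bibitem{Y26} Y.~Yoshida. Bounded-width CSPs are testable with sublinear queries in the bounded-degree model. arXiv:2612.05371, 2026.
\bibitem{Zhuk} D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM}, 67(5), 2020.
\end{thebibliography}

\end{document}
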